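\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dn}{\,\mathrm{d}\nu}
\newcommand{\G}{\mathcal{G}}
\allowdisplaybreaks[2]

\begin{document}

\title[Gradient blow-up for the 2d thin-film equation]{Failure of Lipschitz continuity for the thin-film equation in $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak solutions to the thin-film equation $\partial_t u=-\nabla\cdot(u^n\nabla\Delta u)$ on a two-dimensional substrate were recently shown to be H\"older continuous, with a small and unspecified exponent. We prove that this cannot be improved to Lipschitz continuity, nor to any H\"older exponent that is independent of $n<3$.
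For every $n<3$ sufficiently close to $3$, we give smooth compactly supported initial data for which the gradient blows up in finite time, at the moment when a dry hole closes. We also determine the singularity: At that moment the film lies between two powers $|x|^\sigma$ with $\sigma=(4+o(1))/|\log(3-n)|$.
The proof is an improvement-of-flatness iteration around a logarithmic profile. In the absence of a comparison principle, the main difficulty is to keep track of the free boundary across infinitely many scales.
\end{abstract}

\maketitle

\section{Introduction}

In the lubrication approximation, the height $u\geq0$ of a viscous film driven by surface tension obeys the thin-film equation
\begin{align}\label{tfe}
\partial_t u=-\nabla\cdot(u^n\nabla\Delta u).
\end{align}
The exponent $n$ encodes how the liquid slips along the solid. The value $n=3$ means no slip, $n=2$ means Navier slip, and the range $2<n<3$ is known as weak slippage.

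For $n<3$, the traveling waves and source-type solutions with zero contact angle are continuously differentiable across the contact line. Much less is known about general solutions. In the physical dimension $d=2$, even their boundedness was open until Cornalba, Fischer, and Maringov\'a Kokavcov\'a \cite{CFM} proved H\"older continuity for $2-\sqrt{4/5}<n<3$. Their exponent $\sigma(n)$ comes from a hole-filling argument and is not explicit. This raises the question whether a small exponent is a limitation of the method or a property of the equation. In particular, does the slope of a film with smooth initial data stay bounded? The question also concerns the model itself, since \eqref{tfe} is derived under the assumption of small slopes.

In the present work, we show that the answer is negative. For all $n<3$ close to $3$, a smooth film with a circular dry hole develops an infinite slope at the time $T$ at which the hole closes, and $u(x,T)$ behaves like $|x|^{\sigma}$ with $\sigma\approx4/|\log(3-n)|$. H\"older continuity is therefore the right form of a regularity theorem for \eqref{tfe} in $d=2$, and the exponent must tend to zero in the no-slip limit. To our knowledge, no loss of Lipschitz continuity has previously been proved for \eqref{tfe} in $d=2$.

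\section{Overview of the Literature}

The theory of weak solutions goes back to Bernis and Friedman \cite{BF}. It is built on the decay of the energy $\int|\nabla u|^2\dd x$ and on estimates for the entropies $\int u^{1+\alpha}\dd x$; see \cite{BBD,BP} for $d=1$ and \cite{DGG,BDGG} for higher dimensions. For weak slippage, the decisive tool is the bound of $\int|\nabla u^{(n+2)/6}|^6\dd x$ by the energy dissipation, due to Bernis \cite{Bernis} and Gr\"un \cite{GruenBernis}. With its help, Gr\"un \cite{Gruen} constructed the solutions studied here and in \cite{CFM}. Finite speed of propagation in this regime was proved in \cite{BernisFSP,HS,Gruen}, and criteria for waiting times in terms of the local mass were given in \cite{DF}. Much higher regularity is available near special solutions, see for instance \cite{GKO,GW}.

A different kind of singularity is the rupture of a positive film. For $d=1$ and $0<n<1$ it was recently established by Hilder and Jansen \cite{HJ}; their solutions are still of class $C^2$ at the rupture time.

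For the porous medium equation, the closing of a hole is the classical obstruction to regularity. Solutions are H\"older continuous \cite{CF}, but the pressure of the self-similar focusing solution of Aronson and Graveleau \cite{AG} is not Lipschitz. Angenent and Aronson \cite{AA} showed that this solution describes radial focusing in general. Their analysis relies on comparison arguments, which are not available for \eqref{tfe}.

The idea that focusing also limits the regularity of fourth-order equations was put forward by \'Alvarez-Caudevilla, Evans, and Galaktionov \cite{AEG}, who studied self-similar profiles for the mobility $|u|^n$ by asymptotic and numerical methods. Zheng et al.\ \cite{Zheng} investigated the healing of a hole over a prewetting film for $n=3$, numerically and experimentally, and found self-similarity of the second kind. These two works are the closest to ours. We neither construct nor use a self-similar profile, and work directly with weak solutions of finite mass.

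Finally, we exploit that contact lines are slow when there is little slip. This goes back to Huh and Scriven \cite{HuhScriven}, and was derived from dissipation estimates for spreading droplets by Giacomelli and Otto \cite{GO}.

\section{Main Results}

Throughout the paper, $d=2$ and
\[
n=3-\eps,\qquad L:=\log\frac1\eps .
\]
We consider nonnegative radial initial data $u_0\in C^\infty_{cpt}(\R^2)$ which describe a wide film with a hole:
\begin{equation}\label{data}
\begin{gathered}
u_0=0\text{ in }B_1,\qquad u_0\geq\eps\text{ on }\partial B_2,\qquad u_0\text{ is nondecreasing in $|x|$ on }B_{\eps^{-2}},\\
|u_0-1|\leq L^{-1/2}\text{ for }\eps^{-1/8}\leq|x|\leq\eps^{-2},\qquad\int_{\R^2}|\nabla u_0|^2\dd x\leq\frac{100}{L}.
\end{gathered}
\end{equation}
An example is $u_0(x)=\phi(L^{-1}\log|x|)$, where $\phi$ is a suitable smoothing of the piecewise linear function through $(0,0)$, $(\frac18,1)$, $(3,1)$, $(4,0)$ that vanishes outside $[0,4]$. We denote the radius of the dry hole and its closing time by
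\[
a(t):=\sup\{\rho\geq0: u=0\text{ in }B_\rho\times[0,t]\},\qquad T:=\sup\{t\geq0:a(t)>0\}.
\]

\begin{theorem}[Gradient blow-up at the closing of a hole]\label{Main}
For every $\gamma\in(0,1)$ there is $\eps_0>0$ such that the following holds for $3-\eps_0<n<3$. Let $u_0$ satisfy \eqref{data}, and let $u$ be any radially symmetric solution in the sense of Definition~\ref{DefSol} below. Then $0<T<\infty$, and:
\begin{itemize}
\item[a)] With $R_0:=T^{1/4}$, we have for all $|x|\leq R_0$
\[
\frac12\Big(\frac{|x|}{R_0}\Big)^{\frac{4+\gamma}{|\log(3-n)|}}\leq u(x,T)\leq2\Big(\frac{|x|}{R_0}\Big)^{\frac{4-\gamma}{|\log(3-n)|}}.
\]
\item[b)] There is $c>0$ such that $\|\nabla u(\cdot,t)\|_{L^\infty}\geq c\,(T-t)^{-1/5}$ for all $t\in[0,T)$.
\end{itemize}
\end{theorem}

Part a) and Morrey's embedding have the following consequence.

\begin{corollary}
Any exponent $\sigma(n)$ for which the H\"older continuity theorem of \cite{CFM} holds satisfies
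\[
\limsup_{n\uparrow3}\ \sigma(n)\,|\log(3-n)|\leq4,
\]
even if only smooth initial data are admitted. Moreover, for $n$ close to $3$ the solutions in Theorem~\ref{Main} satisfy $\nabla u(\cdot,T)\notin L^p(\R^2)$ for all $p\geq2+9/L$.
\end{corollary}

Thus no estimate for $\sup_t\|\nabla u\|_{L^p}$ with a fixed $p>2$ can hold throughout the weak slippage regime, and the exponent $2$ provided by the energy is optimal in this sense.

We use the same notion of solution as \cite{CFM}, stated here for $d=2$ and $2<n<3$.

\begin{definition}[Energy-dissipating weak solutions \cite{Gruen,DF}]\label{DefSol}
A function $u\geq0$ on $\R^2\times[0,\infty)$ is a \emph{solution} with initial data $u_0$ if $u(\cdot,t)\to u_0$ in $L^1$ as $t\to0$, and if the following holds on every bounded time interval.
\begin{itemize}
\item[a)] $u\in L^\infty_t(H^1\cap L^1)$ and $\nabla u^{(n+2)/6}\in L^6$, while $u^{(n-2)/2}\nabla u\otimes D^2u$ and $\chi_{\{u>0\}}u^{n/2}\nabla\Delta u$ belong to $L^2$.
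\item[b)] $D^2u^{(1+n+\alpha)/2}\in L^2$ and $\nabla u^{(1+n+\alpha)/4}\in L^4$ for all $\alpha\in(-1,2-n)$.
\item[c)] $u\in H^1_t(W^{1,p})'$ for all $p>2$, and for all $\psi\in L^2_tW^{1,\infty}$
\[
\int\langle\partial_tu,\psi\rangle\dd t=\iint_{\{u>0\}}u^n\nabla\Delta u\cdot\nabla\psi\dd x\dd t.
\]
\end{itemize}
\end{definition}

\begin{remark}
Radial data admit radial solutions. Indeed, the solutions of \cite{Gruen} are limits of solutions to regularized problems on balls, which are obtained from a Galerkin scheme with Neumann eigenfunctions. For radial data one may restrict the scheme to radial eigenfunctions. This affects none of the estimates, and general test functions enter the weak formulation only through their spherical means. Uniqueness is not needed for Theorem~\ref{Main}.
\end{remark}

\begin{remark}
Our $\eps_0$ is not explicit, and we make no claim for Navier slip. Theorem~\ref{Main} identifies the exponent of this particular singularity. We do not prove that all solutions have a H\"older exponent of order $1/L$.
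\end{remark}

\section{Outline of the strategy}

\subsection{A formal computation of the exponent}
The following heuristic is not used in the proofs. The traveling wave $u\sim x_+^{3/n}$ shows that a contact line with apparent slope $\theta$ moves with a speed of order $\eps\theta^3$. Up to powers of $L$, a hole of radius $a$ in a film of height $H$ therefore closes in a time $\tau\sim a^4/(\eps H^3)$. During this time the film relaxes on the much larger scale $R=(\tau H^3)^{1/4}\sim\eps^{-1/4}a$. Between the two scales it is almost harmonic, so that
\[
u\approx H\,\frac{\log(|x|/a)}{\log(R/a)}\approx H\Big(1+\frac4L\log\frac{|x|}{R}\Big).
\]
Outside $B_R$, the film hardly moves before the hole closes. As $R$ shrinks to zero, it thus leaves behind a profile with logarithmic derivative $4/L$.

\subsection{Improvement of flatness}
We zoom in on the point $(0,T)$ using the scaling $u\mapsto H^{-1}u(Rx,T+R^4H^{-n}t)$, which preserves the class of solutions. On each scale, the film is close to $1$ away from the origin, and $w=u-1-\frac4L\log|x|$ almost solves $\partial_tw+\Delta^2w=0$ \emph{across} the origin. Interior regularity for this linear equation then passes the description on to the next scale, with $H$ reduced by the expected factor (Proposition~\ref{Step}).

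\subsection{Controlling the hole}
The main task is to identify the coefficient $4/L$. The energy is compatible with a scenario in which a ring of liquid detaches, runs ahead of the bulk, and wets the origin first. This would end the cascade. We use three ingredients.

\emph{The hole is small.} An estimate for a small power of the mass inside a circle shows that a hole which closes in unit time has radius at most $C\eps^{1/4}$ (Lemma~\ref{Slow}).

\emph{No rings form.} If a mass $\eps^K$ has crossed a circle, the film must at some time have had a thickness polynomial in $\eps$ there. A local entropy estimate preserves this thickness at most later times (Lemma~\ref{Wet}).

\emph{The profile at good times.} Polynomial thickness suffices to follow the harmonic profile down to the edge of the wetted region, at the cost of powers of $L$. Inside that edge, the mass is so small that a comparable disc is exactly dry (Lemma~\ref{Good}).

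\subsection{Notation}
From now on, all solutions are radial with smooth initial data, and $\eps$ is small. We write $A\lesssim B$ if $A\leq CB$ with an absolute constant $C$, and $o(1)$ for quantities that tend to zero as $\eps\to0$, uniformly in the solution. A prime denotes the derivative in $r=|x|$, and $\mathrm{d}\nu:=r\dd r$. We set
\begin{gather*}
p:=\Delta u,\qquad Y:=ru',\qquad j:=\chi_{\{u>0\}}u^{n/2}p',\qquad J:=u^{n/2}j,\\
m(r,t):=\int_0^ru\dn,\qquad E(t):=\int_0^1u'^2\dn,\qquad D(t):=\int_0^1j^2\dn,
\end{gather*}
so that $Y'=rp$ and $\partial_tm=-rJ$. Integrals involving derivatives of $u$ are taken over $\{u>0\}$. The function $a$ is rescaled along with $u$.

By \cite[Theorem~1b)]{CFM}, $u$ is H\"older continuous, and hence bounded, on bounded time intervals. For a.e.\ $t$ we have $u(\cdot,t)\in H^3_{loc}(\{u>0\})$. Since $E$ is lower semicontinuous, bounds on $E$ for a.e.\ $t$ extend to all $t$. Finally, $\mu:=\eps^K$, where $K\geq100$ is the absolute constant from Lemma~\ref{FSP}, and $r_0:=L^{-3}$.

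\section{An improvement-of-flatness estimate for the thin-film equation}

In this section, time is shifted so that the solution starts before time $0$. Let $M\geq25$ be a large absolute constant, which is fixed in the proof of Proposition~\ref{Step}.

\begin{definition}[Flat solutions]\label{DefFlat}
A solution starting at or before time $-1$ is called \emph{flat} if:
\begin{itemize}
\item[(F1)] $a(t)>0$ for $t<0$.
\item[(F2)] $\sup_{[-1,0]}E+\int_{-1}^0D\dd t\leq M/L$, and $\frac12\leq u(1,t)\leq2$ for $t\in[-1,0]$.
\item[(F3)] There is a time $t_0\in[-\eps^{-5},-1]$ such that $\sup_{[t_0,0]}E+\int_{t_0}^0D\dd t\leq1$, the function $u(\cdot,t_0)$ is nondecreasing on $[0,1]$, and $u(r,t_0)\geq\eps^2$ whenever $2a(t_0)\leq r\leq1$.
\end{itemize}
With $Q:=B_1\times(-1,0)$, we define the \emph{excess} $\beta$ by
\[
w:=u-1-\frac4L\log|x|,\qquad\beta:=\|w\|_{L^1(Q)}.
\]
\end{definition}

For $0<r<s\leq1$, the Cauchy--Schwarz inequality gives
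\begin{align}\label{CS}
|u(r)-u(s)|\leq\Big(E\log\frac sr\Big)^{1/2},\qquad|p(r)-p(s)|\leq D^{1/2}\Big(\int_r^su^{-n}\frac{\mathrm{d}\rho}{\rho}\Big)^{1/2},
\end{align}
the latter provided that $u>0$ on $[r,s]$. Under (F2), it follows that $\frac14\leq u\leq3$ for $r_0/2\leq r\leq1$, and that $u(\cdot,t)$ is bounded in $L^q(B_1)$ for each $q<\infty$. A smooth average of $p$ over $(\frac12,1)$ is $O(E^{1/2})$, so we also have
\begin{align}\label{pbound}
|p(r)|\lesssim(E+D)^{1/2}(1+|\log r|)^{1/2}\qquad\text{for }r_0\leq r\leq1.
\end{align}

Theorem~\ref{Main} will follow by iterating the next statement.

\begin{proposition}[Improvement of flatness]\label{Step}
There are absolute constants $\lambda\in(0,\frac14]$ and $M$ with the following property. Let $u$ be flat with $a(0)=0$ and $\beta\leq M^{1/4}L^{-1/2}$. Then
\[
a(-1)\geq\eps,\qquad u=1+o(1)\text{ on }[\lambda,1]\times[-1,0].
\]
Moreover, there is $h>0$ with
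\[
\Big|\log h-\frac4L\log\lambda\Big|\leq C\beta+o(1/L)
\]
such that $\tilde u(x,t):=h^{-1}u(\lambda x,\lambda^4h^{-n}t)$ satisfies \emph{(F1)} and \emph{(F2)} and has excess
\[
\tilde\beta\leq\tfrac12\beta+o(1/L).
\]
\end{proposition}

\begin{proof}
The information on the hole comes from Lemma~\ref{Good} below, which provides a set $\G$ of good times. Its part a) and the monotonicity of $a$ give $a(-1)\geq\eps$. In Steps 1 and 2, implicit constants do not depend on $\lambda$ or $M$ unless indicated.

\emph{Step 1: Uniform closeness to $1$.}
Let $\bar u(t):=\int\xi u\dn$, where $\xi\in C^\infty_{cpt}(\frac12,1)$ is nonnegative with $\int\xi\dn=1$. Since $|\frac{d}{dt}\bar u|\lesssim D^{1/2}$, the oscillation of $\bar u$ on $[-1,0]$ is $O((M/L)^{1/2})$. Its time average is $1+O(\beta+1/L)$. By \eqref{CS},
\begin{align}\label{supbound}
|u(r,t)-1|\lesssim(M/L)^{1/2}(1+|\log r|)^{1/2}\qquad\text{on }(0,1]\times[-1,0].
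\end{align}
In particular, $u=1+o(1)$ for $r\geq r_0$. Lemma~\ref{Good}b) now reads
\begin{align}\label{core}
Y(r_0,t)=\frac{4+o(1)}{L},\qquad\int_0^{r_0}u'^2\dn\leq\frac5L\qquad\text{for }t\in\G.
\end{align}

\emph{Step 2: Decay of the energy.}
There is a set of positive measure of times $t_*\in\G\cap(-1,-\frac12)$ with $D(t_*)\leq4M/L$. At such a time, \eqref{pbound} gives $|Y(r)-Y(r_0)|\lesssim(M/L)^{1/2}r^{3/2}$ for $r\geq r_0$. Together with \eqref{core}, we obtain
\[
\int_0^{2\lambda}u'^2(\cdot,t_*)\dn\leq\frac{6+C\lambda^3M}{L}.
\]
We apply the energy identity \eqref{energy} from time $t_*$, with a weight $0\leq\psi\leq1$ that equals one in $B_\lambda$ and is supported in $B_{2\lambda}$. Let $g:=u-1$ on $I:=(\lambda,2\lambda)$. The right-hand side of \eqref{energy} is at most $C_\lambda(M/L)^{1/2}\|g\|_{L^2_tH^2(I)}$. By (F2), \eqref{pbound}, and \eqref{supbound},
\[
\|g\|^2_{L^2_tH^3(I)}\leq C_\lambda\frac ML,\qquad\|g\|^2_{L^2_tL^1(I)}\leq\|g\|_{L^\infty_tL^1(I)}\|g\|_{L^1_tL^1(I)}\leq C_\lambda\frac{M^{3/4}}{L}.
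\]
The interpolation inequality $\|g\|_{H^2}\leq C_\lambda\|g\|_{H^3}^{5/7}\|g\|_{L^1}^{2/7}$ therefore bounds that right-hand side by $C_\lambda M^{27/28}/L$. Hence
\begin{align}\label{decay}
\sup_{[-\frac12,0]}\int_0^\lambda u'^2\dn+\int_{-\frac12}^0\int_0^\lambda j^2\dn\dd t\leq\frac{C+C\lambda^3M+C_\lambda M^{27/28}}{L}\leq\frac{M}{2L},
\end{align}
provided that $\lambda$ is small and $M$ is large depending on $\lambda$. Step 4 imposes one more smallness condition on $\lambda$, and Step 1 in Section~\ref{SecProof} one more lower bound on $M$. Both are absolute, and we now regard $\lambda$ and $M$ as fixed.

\emph{Step 3: The linearized equation.}
We claim that for all $\varphi\in C^\infty_{cpt}(Q)$
\begin{align}\label{almost}
\Big|\iint_Qw\,(-\partial_t\varphi+\Delta^2\varphi)\dd x\dd t\Big|\leq o(1)\Big(\beta+\frac1L\Big)\sup_t\|\varphi(\cdot,t)\|_{C^3}.
\end{align}
By averaging over rotations we may assume that $\varphi$ is radial, and we normalize $\sup_t\|\varphi\|_{C^3}=1$. By the equation, the integral equals $2\pi\iint(J\varphi'-w'(\Delta\varphi)')\dn\dd t$. We integrate by parts twice on $(r_0,1)$ and use $rw'=Y-4/L$. For a.e.\ $t$, this gives
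\begin{align*}
\int_0^1\big(J\varphi'-w'(\Delta\varphi)'\big)\dn
={}&\int_0^{r_0}\big(J\varphi'-w'(\Delta\varphi)'\big)\dn-r_0\,p(r_0)\varphi'(r_0)\\
&+\int_{r_0}^1(u^n-1)p'\varphi'\dn+\Big(Y(r_0)-\frac4L\Big)\Delta\varphi(r_0).
\end{align*}
After integration in time, the first two terms are $O(r_0^{1/2})=o(1/L)$, by H\"older's inequality and \eqref{pbound}. The third is bounded by
\[
C\|u-1\|_{L^2(Q\cap\{r>r_0\})}\|j\|_{L^2(Q)}\lesssim\sup_{r\geq r_0}|u-1|^{1/2}\Big(\beta+\frac1L\Big)^{1/2}L^{-1/2}\leq o(1)\Big(\beta+\frac1L\Big).
\]
For $t\in\G$, the last term is $o(1/L)$ by \eqref{core}. The other times form a set of measure $O(1/L)$. Averaging $Y$ over $(r_0,2r_0)$ gives $|Y(r_0)|\lesssim E^{1/2}+r_0^2\sup_{(r_0,2r_0)}|p|$, so they contribute $O(L^{-3/2})$. This proves \eqref{almost}.

\emph{Step 4: Rescaling.}
By Lemma~\ref{Linear}, there is a constant $c$ with $|c|\lesssim\beta$ and
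\[
\|w-c\|_{L^1(B_\lambda\times(-2\lambda^4,0))}\leq C\lambda^7\beta+o(1)(\beta+1/L),
\]
where $C$ is independent of $\lambda$ and $M$. Set $h:=1+\frac4L\log\lambda+c=1+o(1)$. Then $\log h$ is as claimed, and
\[
\tilde u-1-\frac4L\log|x|=\frac{w(\lambda x,\lambda^4h^{-n}t)-c}{h}+\Big(\frac1h-1\Big)\frac4L\log|x|.
\]
Thus $\tilde\beta\leq(C\lambda+o(1))\beta+o(1/L)$, which is the asserted bound if $C\lambda\leq\frac14$. The rescaling multiplies the left-hand side of \eqref{decay} by $h^{-2}$, so (F2) for $\tilde u$ follows from \eqref{decay} and \eqref{supbound}. Property (F1) is unaffected.
\end{proof}

\subsection{The speed of the contact line}

\begin{lemma}\label{Slow}
Let $t_1\in[-1,0]$. Assume \emph{(F1)}, and assume \emph{(F2)} with $[-1,0]$ replaced by $[t_1,0]$. If $a(0)=0$, then $a(t_1)<C_1\eps^{1/4}$ for an absolute constant $C_1$.
\end{lemma}

\begin{proof}
Suppose that $a(t_1)\geq\rho:=C_1\eps^{1/4}$. Let $\theta(t):=(\eps^{-1}(1+D(t)))^{1/5}$. By \eqref{heightmass}, for a.e.\ $t$ and all $r\in[\rho/2,\rho]$,
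\[
u^{n-1}\lesssim(\theta\rho^{-6/5}m)^q\leq\theta\rho^{-6/5}m^q,\qquad q:=\frac{5(n-1)}{n+7}\in\Big[1-\frac\eps2,1\Big].
\]
For $\kappa\in(0,1)$, let $S(t):=\int_{\rho/2}^\rho(m+\kappa)^\eps\dd r$. We use $\partial_tm=-ru^{n/2}j$, and then substitute $u\dn=\mathrm{d}m$. This yields
\begin{align*}
\frac{dS}{dt}&\leq\eps D^{1/2}\Big(\int_{\rho/2}^\rho(m+\kappa)^{2\eps-2}u^n\dn\Big)^{1/2}\\
&\lesssim\eps D^{1/2}\theta^{1/2}\rho^{-3/5}\Big(\int_0^{C}s^{2\eps-2+q}\dd s\Big)^{1/2}\lesssim\eps^{2/5}\rho^{-3/5}(1+D)^{3/5}.
\end{align*}
In the last step we used $2\eps-1+q\geq\eps$. We integrate from $t_1$, where $m=0$ on $[0,\rho]$, and let $\kappa\to0$. Since $m$ is nondecreasing in $r$, we obtain for all $t\in[t_1,0]$
\[
\frac\rho4\,m(\tfrac34\rho,t)^\eps\leq C\eps^{2/5}\rho^{-3/5}=CC_1^{-8/5}\rho\leq\frac\rho8,
\]
if $C_1$ is large. Hence $m(\frac34\rho,t)\leq2^{-1/\eps}\leq\mu$. Lemma~\ref{FSP} gives $a(0)\geq\frac38\rho$, a contradiction.
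\end{proof}

\subsection{The thickness of the wetted region}
For a flat solution and $t\in[-1,0]$, we define the inner edge of the wetted region by
\[
b(t):=\max\{r\in[0,1]:m(r,s)\leq\mu\text{ for all }s\in[t_0,t]\}.
\]

\begin{lemma}\label{Wet}
There is an absolute constant $K'$ such that the following holds for every flat solution. For all $t\in(-1,0)$ outside a set of measure at most $\eps$,
\[
u(r,t)\geq\eps^{K'}\qquad\text{whenever }\max\{b(t),\eps\}\leq r\leq\tfrac12.
\]
\end{lemma}

\begin{proof}
Let $\ell:=\mu^6$, and consider the grid points $z_i:=i\ell\in[\eps,\frac34]$. Let $t_i$ be the first time in $[t_0,0]$ with $m(z_i,t_i)\geq\mu$; indices for which there is no such time are discarded. Set $I_i:=[z_i-3\ell,z_i+3\ell]$. By (F3) and \eqref{CS}, the oscillation of $u(\cdot,t)$ on $I_i$ is at most $\eps^{-1}\mu^3$ for all $t\in[t_0,0]$.

\emph{Step 1: There is $s_i\in[t_0,t_i]$ with $u(\cdot,s_i)\geq\mu^3$ on $I_i$.}
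Let $U$ be the maximum of $u$ on $[z_i,z_i+\ell]\times[t_0,t_i]$. By the oscillation bound, it suffices to show $U\geq\mu^{2.8}$. If $m(z_i+\ell,t_0)\geq\mu/2$, then $U\geq\mu$ because $u(\cdot,t_0)$ is nondecreasing. Otherwise, $m(r,t_i)-m(r,t_0)\geq\mu/2$ for all $r\in[z_i,z_i+\ell]$. Integrating in $r$ and using (F3), we get
\[
\frac{\mu\ell}2\leq\int_{t_0}^{t_i}\int_{z_i}^{z_i+\ell}|J|\dn\dd t\leq U^{n/2}(\ell\eps^{-5})^{1/2}.
\]
Thus $U^n\geq\mu^8\eps^5/4$. Since $K\geq100$ and $n\geq2.9$, this implies $U\geq\mu^{2.8}$.

\emph{Step 2: The thickness persists.}
We apply Lemma~\ref{Entropy} on $[s_i,0]$, with a cutoff supported in $I_i$ and equal to one on $I_i':=[z_i-2\ell,z_i+2\ell]$. We sum over the at most $\ell^{-1}$ indices and use Chebyshev's inequality in time. This yields $P=\eps^{-C}$ such that, for $t$ outside a set of measure $\eps$,
\begin{align}\label{H2}
\int_{I_i'}u^{2-n}\dd r+\int_{I_i'\cap\{u>0\}}u''^2\dd r\leq P\qquad\text{for all $i$ with }t_i\leq t.
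\end{align}
By Lemma~\ref{BernisLemma}a), we may assume that $u'$ tends to zero at the zeros of $u(\cdot,t)$. So \eqref{H2} means that $u(\cdot,t)\in H^2(I_i')$.

Let $r$ be as in the statement, and choose $z_i\in(r,r+\ell]$. Then $t_i\leq t$. By \eqref{H2} and $u\geq0$,
\[
u(r+y)\leq u(r+y)+u(r-y)\leq2u(r)+CP^{1/2}y^{3/2}\qquad\text{for }0\leq y\leq\ell.
\]
If $u(r)\leq k$ for some $k\in(0,\ell^{3/2}]$, then $u\lesssim P^{1/2}k$ on an interval of length $k^{2/3}$. The first term in \eqref{H2} then gives $k^{n-8/3}\gtrsim P^{-3/2}$. As $n-\frac83\geq\frac15$, we conclude that $u(r)\gtrsim\min\{\ell^{3/2},P^{-8}\}$.
\end{proof}

\subsection{The profile at good times}

\begin{lemma}\label{Good}
Let $u$ be flat. There is a set $\G\subset(-1,0)$ with $|(-1,0)\setminus\G|\leq2M/L$ such that for all $t\in\G$:
\begin{itemize}
\item[a)] We have $a(t)\gtrsim\eps^{1/4}L^{-5/4}$.
\item[b)] If $a(0)=0$, then
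\[
Y(r_0,t)=\frac{4+o(1)}{L}\,u(r_0,t),\qquad\int_0^{r_0}u'^2\dn=\frac{4+o(1)}{L}\,u(r_0,t)^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\G$ consist of the times at which $D(t)\leq1$ and the conclusions of Lemmas~\ref{Wet} and~\ref{BernisLemma} hold. Fix $t\in\G$, and write $b:=b(t)$, $\rho:=\max\{b,\eps\}$, and $A:=Y(r_0)$. Since $u\geq\frac14$ on $[r_0/2,1]$, we have $\rho<r_0$. Moreover,
\begin{align}\label{thin}
u(\rho)\leq\eps^{1/2}.
\end{align}
This follows from the first inequality in \eqref{heightmass} if $\rho=\eps$, and from the second one and $m(b)\leq\mu$ if $\rho=b$.

\emph{Step 1: $Y$ is almost constant on $[\rho,r_0]$.}
Let $r_1$ be the largest radius in $[\rho,r_0]$ with $u(r_1)=\frac18$. On $[r_1,r_0]$, the estimates \eqref{CS} and \eqref{pbound} give $|p|\lesssim L^{1/2}$, and hence $|Y-A|\lesssim r_0^2L^{1/2}=L^{-11/2}$. Since
\[
\int_{r_1}^{r_0}Y\frac{\mathrm{d}r}{r}=u(r_0)-\frac18\geq\frac18\qquad\text{and}\qquad\log\frac{r_0}{r_1}\leq L,
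\]
we infer that $A\geq1/(9L)$.

Let $[r_2,r_1]\subset[\rho,r_1]$ be the maximal interval on which $Y\geq A/2$. There $u$ is increasing, and $\mathrm{d}r/r=\mathrm{d}u/Y\lesssim L\dd u$. By \eqref{CS}, we have on this interval
\[
|p(r)|\lesssim L^{1/2}+\big(L\,u(r)^{1-n}\big)^{1/2}\lesssim\frac{L^{1/2}}{u(r)}.
\]
Using Lemma~\ref{Wet}, we obtain
\[
|Y(r)-Y(r_1)|\leq r_0^2\int_r^{r_1}|p|\frac{\mathrm{d}s}{s}\lesssim r_0^2L^{3/2}\int_{\eps^{K'}}^1\frac{\mathrm{d}u}{u}\lesssim L^{-7/2}.
\]
This is much smaller than $A$. Therefore $r_2=\rho$, and
\begin{align}\label{Yconst}
Y=(1+o(1))A\quad\text{on }[\rho,r_0].
\end{align}

\emph{Step 2: The dry hole is comparable to $B_\rho$.}
At $r=\rho$, the slope bound \eqref{slope} and \eqref{thin} give $\rho^{-4}Y(\rho)^5\lesssim\eps^{-1}$. Hence $\rho\gtrsim\eps^{1/4}L^{-5/4}$, and in particular $\rho=b$.

We must have $a(t_0)\geq b/3$. Otherwise (F3) would give $u(\cdot,t_0)\geq\eps^2$ on $[\frac23b,b]$, contradicting $m(b,t_0)\leq\mu$. Lemma~\ref{FSP}, applied to the ball $B_{b/3}$ on $[t_0,t]$, now yields $a(t)\geq b/6$. This proves a).

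\emph{Step 3: The coefficient.}
If $a(0)=0$, Lemma~\ref{Slow} shows that $b\leq6a(-1)\lesssim\eps^{1/4}$. Together with Step 2, this means that $\log(r_0/b)=L/4+O(\log L)$. By \eqref{thin} and \eqref{Yconst},
\[
u(r_0)=(1+o(1))\frac{AL}4,\qquad\int_b^{r_0}u'^2\dn=\int_b^{r_0}Y^2\frac{\mathrm{d}r}{r}=(1+o(1))\frac{A^2L}4.
\]
The energy inside $B_b$ is negligible, because by Lemma~\ref{BernisLemma}c)
\[
\int_0^bu'^2\dn\leq\Big(\int_0^1u^{n-4}u'^6\dn\Big)^{1/3}\Big(\int_0^bu^{(1+\eps)/2}\dn\Big)^{2/3}\lesssim\eps^{-2/3}\mu^{1/3}.
\]
This proves b).
\end{proof}

\section{Proof of Theorem~\ref{Main}: the singularity at the closing time}\label{SecProof}

\begin{proof}[Proof of Theorem~\ref{Main}]
We return to the original variables. There are three steps.

\emph{Step 1: The closing time and the first scale.}
Letting $\psi\to1$ in \eqref{energy}, which is allowed since $u^{n/2}D^2u\in L^2$ by Definition~\ref{DefSol}b), we obtain
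\begin{align}\label{global}
\sup_{t\geq0}\int_0^\infty u'^2\dn+\int_0^\infty\!\!\int_0^\infty j^2\dn\dd t\leq\frac{25}{L}.
\end{align}
This bound is invariant under $u\mapsto u(Rx,R^4t)$. If $T<\infty$, then $a(T)=0$. Otherwise we could rescale the hole at time $T$ to radius one, and Lemma~\ref{FSP} and the continuity of $u$ would keep it open beyond $T$.

For $R\in[\eps^{-1/5},\eps^{-3/2}]$, consider $u^R(x,t):=u(Rx,R^4(t+1))$. Define its average $\bar u$ as in Step 1 of the proof of Proposition~\ref{Step}. By \eqref{data}, $|\bar u(-1)-1|\leq L^{-1/2}$. As long as $\bar u\leq2$, we have $|\frac{d}{dt}\bar u|\lesssim D^{1/2}$. By \eqref{global} and \eqref{CS}, it follows that
\[
|u^R(r,t)-1|\lesssim L^{-1/2}(1+|\log r|)^{1/2}\qquad\text{on }(0,1]\times[-1,0],
\]
with a constant independent of $M$. Thus $u^R$ satisfies (F2), and its excess is at most $CL^{-1/2}\leq M^{1/4}L^{-1/2}$ if $M$ is large. By \eqref{data}, it also satisfies (F3) with $t_0=-1$.

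Recall that the initial radius of the hole lies in $[1,2]$. Suppose that $T\leq R^4$ for $R=\eps^{-1/5}$. We apply Lemma~\ref{Slow} to $u^R$, shifted in time so that the hole closes at time $0$. This gives $\eps^{1/5}<C_1\eps^{1/4}$, which is false. Suppose next that $T\geq R^4$ for $R=\eps^{-3/2}$. Then $u^R$ is flat, and Lemma~\ref{Good}a) gives $2\eps^{3/2}\gtrsim\eps^{1/4}L^{-5/4}$, which is false as well.

Therefore $R_0=T^{1/4}\in[\eps^{-1/5},\eps^{-3/2}]$. The solution $u^{R_0}$ is flat, and its hole closes at time $0$.

\emph{Step 2: The iteration.}
Set $R_k:=\lambda^kR_0$ and $H_0:=1$. We construct heights $H_k$ such that
\[
u^{(k)}(x,t):=H_k^{-1}u(R_kx,T+\tau_kt),\qquad\tau_k:=R_k^4H_k^{-n},
\]
is flat with excess $\beta_k\leq M^{1/4}L^{-1/2}$. The case $k=0$ is Step 1. Suppose that the claim holds up to $k$, and let $H_{k+1}:=h_kH_k$ with $h_k$ from Proposition~\ref{Step}. Then $u^{(k+1)}$ satisfies (F1) and (F2). Iterating the bounds of the proposition, we get for $i\leq k$
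\begin{equation}\label{hk}
\begin{aligned}
\beta_{i+1}&\leq2^{-i-1}\beta_0+o(1/L)\leq M^{1/4}L^{-1/2},\\
\log h_i&=\frac{4+o(1)}{L}\log\lambda+O(2^{-i}L^{-1/2}),
\end{aligned}
\end{equation}
uniformly in $i$ and $k$.

It remains to check (F3). Let $N:=\lceil L/|\log\lambda|\rceil$, so that $\lambda\eps\leq\lambda^N\leq\eps$, and let $i:=\max\{k+1-N,0\}$. Since $N\lesssim L$, \eqref{hk} shows that $H_i/H_{k+1}$ is bounded above and below by absolute constants. Hence $t_0:=-\tau_i/\tau_{k+1}$ lies in $[-C\eps^{-4},-1]$. Property (F2) for $u^{(i)}$ gives
\[
\sup_{[t_0,0]}E+\int_{t_0}^0D\dd t\lesssim\frac1L\qquad\text{for }u^{(k+1)}.
\]
If $k+1\geq N$, Proposition~\ref{Step} applied to $u^{(i)}$ shows that $a(T-\tau_i)\geq\eps R_i\geq R_{k+1}$. For $u^{(k+1)}$, the whole unit ball is then dry up to time $t_0$, and the remaining conditions in (F3) are trivial. If $k+1<N$, then $t_0$ corresponds to the initial time, and these conditions follow from \eqref{data}. This completes the induction.

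\emph{Step 3: Conclusion.}
Summing \eqref{hk}, we find
\[
\log H_k=\frac{4+o(1)}{L}\log\frac{R_k}{R_0}+o(1),
\]
uniformly in $k$. By Proposition~\ref{Step},
\[
u(r,t)=(1+o(1))H_k\qquad\text{for }R_{k+1}\leq r\leq R_k,\quad T-\tau_k\leq t\leq T.
\]
Taking $t=T$ and noting that $\lambda^{5/L}=1+o(1)$, we obtain a) for $x\neq0$. By continuity, $u(0,T)=0$.

For b), let $T-\tau_k\leq t<T-\tau_{k+1}$. Then $u(0,t)=0$, and so
\[
\|\nabla u(\cdot,t)\|_{L^\infty}\geq\frac{H_k}{2R_k}\gtrsim R_0^{-1/5}R_k^{-4/5}.
\]
Since $T-t\geq\tau_{k+1}\gtrsim R_k^4$, the claim follows.
\end{proof}

\appendix

\section{Relevant inequalities}

\begin{lemma}[Weighted energy identity, {\cite[Lemma~A.3]{DF}}]
Let $u$ be a solution, and let $\psi\in C^2_{cpt}(\R^2)$ be nonnegative. For a.e.\ $t_1\leq t_2$, and also for a.e.\ $t_2$ if $t_1$ is the initial time,
\begin{equation}\label{energy}
\begin{aligned}
&\frac12\int\psi|\nabla u|^2\dd x\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\psi\,u^n|\nabla\Delta u|^2\dd x\dd t\\
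&\qquad=-\int_{t_1}^{t_2}\!\!\int u^n\nabla\Delta u\cdot\big(\Delta u\nabla\psi+D^2u\nabla\psi+D^2\psi\nabla u\big)\dd x\dd t.
\end{aligned}
\end{equation}
\end{lemma}

Next we need radial versions of the inequalities of Bernis \cite{Bernis} and Gr\"un \cite{GruenBernis}, with explicit dependence on $\eps$. A \emph{cutoff of width $\ell$} is a smooth radial function $0\leq\zeta\leq1$ with $\ell|\nabla\zeta|+\ell^2|D^2\zeta|\lesssim1$. For such a cutoff supported in $B_\rho$, we abbreviate
\[
X_\zeta:=\int\zeta^6u^{n-4}u'^6\dn,\qquad D_\zeta:=\int\zeta^6j^2\dn,\qquad W:=\ell^{-6}\int_0^\rho u^{n+2}\dn.
\]
H\"older's inequality gives
\begin{align}\label{Holder}
\ell^{-k}\int\zeta^{6-k}u^{n-4+k}|u'|^{6-k}\dn\leq X_\zeta^{1-k/6}W^{k/6}\qquad\text{for }0<k<6.
\end{align}

\begin{lemma}[Bernis--Gr\"un inequalities as $n\uparrow3$]\label{BernisLemma}
For a.e.\ $t$, the following statements hold.
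\begin{itemize}
\item[a)] On each component of $\{u>0\}$, the derivative $u'$ tends to zero at every endpoint $r>0$.
\item[b)] We have $X_\zeta\lesssim\eps^{-2}D_\zeta+\eps^{-6}W$.
\item[c)] Suppose that $u(0)=0$, $E\leq1$, and $\frac14\leq u\leq3$ on $[\frac12,1]$. Set $\theta:=(\eps^{-1}(1+D))^{1/5}$. Then $\int_0^1u^{n-4}u'^6\dn\lesssim\eps^{-2}(1+D)$, and for $r\in(0,1]$
\begin{gather}
r\,u^{n-3}|u'|^5\lesssim\theta^5\quad\text{where }u>0,\label{slope}\\
u^{(n+2)/5}\lesssim\theta\,r^{4/5},\qquad u^{(n+7)/5}\lesssim\theta\,r^{-6/5}m.\label{heightmass}
\end{gather}
\end{itemize}
\end{lemma}

\begin{proof}
On $\{u>0\}$, define
\[
G:=r\,u^{n-3}u'^5,\qquad\Phi:=r\,u^{n-2}u'^3\Big(u''+\frac{u'}{5r}\Big)-\frac{n-2}5\,G.
\]
Direct differentiation gives
\begin{align}
\frac{G'}r&=5u^{n-3}u'^4\Big(u''+\frac{u'}{5r}\Big)-\eps u^{n-4}u'^6,\label{Gid}\\
\frac{\Phi'}r&=u^{n-2}u'^3p'+u^{n-2}u'^2\Big(3u''^2+\frac45\frac{u''u'}r+\frac{u'^2}{r^2}\Big)+\frac{(n-2)\eps}5u^{n-4}u'^6.\label{Phiid}
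\end{align}
The quadratic form in \eqref{Phiid} is comparable to $|D^2u|^2=u''^2+u'^2/r^2$.

For a.e.\ $t$, Definition~\ref{DefSol}a) shows that $G'$, $\Phi'$, and $(|G|+|\Phi|)|u'|/u$ are integrable with respect to $\mathrm{d}r$ on $\{u>0\}$. The function $|u'|/u$ is not integrable up to a zero of $u$. Hence $G$ and $\Phi$ have limits at the zeros which bound the components of $\{u>0\}$, and these limits vanish. This proves a), and it lets us integrate \eqref{Phiid} over $\{u>0\}$ without boundary terms at the zeros. If $u(0)>0$, there is no boundary term at the origin either, since $u$ is of class $H^3$ near it.

For b), we multiply \eqref{Phiid} by $\zeta^6$ and integrate. With $Z_\zeta:=\int\zeta^6u^{n-2}u'^2|D^2u|^2\dn$, the bound \eqref{Holder} gives
\[
Z_\zeta+\eps X_\zeta\lesssim(X_\zeta D_\zeta)^{1/2}+Z_\zeta^{1/2}X_\zeta^{1/3}W^{1/6}+X_\zeta^{5/6}W^{1/6}.
\]
Young's inequality yields b).

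For c), note that $\|u'\|_{L^2}\lesssim1$ and $\|u'\|_{H^2}\lesssim(1+D)^{1/2}$ on $(\frac12,1)$. By interpolation, $|u'(1)|\lesssim(1+D)^{1/8}$ and $|u''(1)|\lesssim(1+D)^{3/8}$. Thus $|G(1)|+|\Phi(1)|\lesssim1+D$. Let $X$ and $Z$ be defined as above, with $\zeta$ replaced by $\chi_{(0,1)}$. Integrating \eqref{Phiid} over $(0,1)$, we get
\[
Z+\eps X\lesssim(XD)^{1/2}+1+D.
\]
Hence $X\lesssim\eps^{-2}(1+D)$ and $Z\lesssim\theta^5$. Using \eqref{Phiid} once more, we see that $|\Phi|\lesssim\theta^5$ on $(0,1]$.

On each component of $\{u>0\}\cap(0,1]$, the function $|G|$ attains its maximum either at $r=1$ or at an interior point. At an interior maximum with $G\neq0$, \eqref{Gid} shows that $\Phi=-\frac{1-2\eps}5G$. This proves \eqref{slope}.

In terms of $v:=u^{(n+2)/5}$, the bound \eqref{slope} reads $|v'|\leq C_2\theta r^{-1/5}$. As $v(0)=0$, we get $v(r)\leq\frac54C_2\theta r^{4/5}$. Let $y:=v(r)r^{1/5}/(4C_2\theta)\leq r/2$. Then $v\geq v(r)/2$ on $[r-y,r]$, and so $m(r)\gtrsim r\,y\,u(r)$. This proves \eqref{heightmass}.
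\end{proof}

\section{Miscellaneous}

The first lemma follows the scheme of \cite{DF}, in which mass and energy estimates are iterated together. We need to know that its smallness threshold is polynomial in $\eps$.

\begin{lemma}[Finite speed of propagation]\label{FSP}
There is an absolute constant $K\geq100$ with the following property. Let $\rho\in[\eps^2,1]$, $0\leq t_2-t_1\leq\eps^{-5}$, and $a(t_1)\geq\rho$. If $\int_0^\rho u'^2\dn\leq1$ and $m(\rho,t)\leq\eps^K$ for all $t\in[t_1,t_2]$, then $a(t_2)\geq\rho/2$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff of width $\ell$ supported in a ball of radius at most $\rho$. Set $V:=\ell^{-2}\int\zeta^4u^n|D^2u|^2\dn$, which is finite for a.e.\ $t$ by Definition~\ref{DefSol}b). We multiply the identity
\[
\frac1r(ru^nu'u'')'=u^n|D^2u|^2+u^nu'p'+nu^{n-1}u'^2u''
\]
by $\zeta^4$ and integrate. Boundary terms vanish by the argument in the proof of Lemma~\ref{BernisLemma}. Using \eqref{Holder} and Young's inequality, we obtain
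\[
V\lesssim D_\zeta^{1/2}\Theta^{1/2}+\Theta,\qquad\Theta:=X_\zeta^{2/3}W^{1/3}+X_\zeta^{1/3}W^{2/3}.
\]
For $\psi=\zeta^6$, the spatial integral on the right-hand side of \eqref{energy} is at most $CD_\zeta^{1/2}(V+\Theta)^{1/2}$, and all terms in \eqref{energy} vanish before time $t_1$. Lemma~\ref{BernisLemma}b) and Young's inequality therefore give
\begin{align}\label{Cacc}
\sup_{[t_1,t_2]}\int\zeta^6u'^2\dn+\int_{t_1}^{t_2}D_\zeta\dd t\lesssim\eps^{-4}\int_{t_1}^{t_2}W\dd t.
\end{align}

Let $\rho_i:=\frac\rho2(1+2^{-i})$ and $y_i:=\sup_{[t_1,t_2]}\int_0^{\rho_i}u^{n+2}\dn$. We write $P_i$ for quantities bounded by $C^i\eps^{-C}$. Suppose that $y_i\leq1$. By \eqref{Cacc}, the energy and the total dissipation in the ball of radius $\frac12(\rho_i+\rho_{i+1})$ are at most $P_iy_i$. Testing the equation with a cutoff supported in this ball, we find $m(\rho_{i+1},t)\leq P_iy_i^{1/2}$. The Sobolev inequality on $B_{\rho_{i+1}}$ then gives
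\[
y_{i+1}\leq P_iy_i^{(n+2)/2}\leq P_iy_i^2.
\]
Moreover, $y_0\leq\sup_t(m(\rho,t)\int_0^\rho u^{2n+3}\dn)^{1/2}\lesssim\eps^{K/2}$. If $K$ is large, the recursion implies $y_i\leq1$ for all $i$ and $y_i\to0$.
\end{proof}

The second lemma is a local form of the entropy estimate of \cite{BF,BDGG}. We derive it from Definition~\ref{DefSol}, because we need to start it at arbitrary times.

\begin{lemma}[Local entropy estimate]\label{Entropy}
Let $\zeta$ be a cutoff of width $\ell\leq\eps$ supported in $\{\eps/2\leq r\leq1\}$. Suppose that $\sup_{[t_1,t_2]}E+\int_{t_1}^{t_2}D\dd t\leq1$. Then
\[
\sup_{[t_1,t_2]}\int\zeta^4u^{2-n}\dn+\int_{t_1}^{t_2}\!\!\int_{\{u>0\}}\zeta^4u''^2\dn\dd t\lesssim\int\zeta^4u(\cdot,t_1)^{2-n}\dn+\frac{t_2-t_1}{\ell^2},
\]
where $u^{2-n}:=\infty$ at the zeros of $u$.
\end{lemma}

\begin{proof}
Let $\omega:=1-\eps/2$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For $\kappa,\delta>0$, set
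\[
f(s):=\chi\Big(\frac s\kappa\Big)\Big(\frac s{s+\delta}\Big)^\omega,\qquad F(s):=\int_s^\infty(z-s)f(z)z^{-n}\dd z.
\]
Dots denote derivatives in $s$. The function $f$ is nondecreasing with $0\leq f\leq1$, and its second factor is concave. Therefore $\ddot f\leq C\delta^{-\omega}s^{\omega-2}\chi_{[\kappa,2\kappa]}$. By the monotonicity of $f$ and the Cauchy--Schwarz inequality,
\[
\dot F(s)^2\lesssim\Big(\int_{2s}^\infty fz^{-n}\dd z\Big)^2\leq\int_{2s}^\infty fz^{1-n}\dd z\int_{2s}^\infty z^{-1-n}\dd z\lesssim s^{-n}F(s).
\]

Since $J\in L^2$, and since $\dot F$ and $\ddot F=fs^{-n}$ are bounded, the chain rule applies to $S(t):=\int\zeta^4F(u)\dn$. It gives
\[
\frac{dS}{dt}=\int\zeta^4f(u)u'p'\dn+\int(\zeta^4)'\dot F(u)J\dn.
\]
The last term is at most $C\ell^{-1}(DS)^{1/2}$. For the first one, we use the identity
\[
\frac1r\Big(rfu'\Big(u''+\frac{u'}{3r}\Big)-\frac r3\dot fu'^3\Big)'=fu'p'+f\Big(u''^2+\frac23\frac{u''u'}r+\frac{u'^2}{r^2}\Big)-\frac13\ddot fu'^4,
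\]
where $f$ and its derivatives are evaluated at $u$. We multiply by $\zeta^4$ and integrate by parts. In the resulting term $\int(\zeta^4)'\dot f(u)u'^3\dn$, we write $\dot f(u)u'=(f(u))'$ and integrate by parts again. Since $\ell\lesssim r$ on the support of $\zeta$, Young's inequality yields
\[
\frac{dS}{dt}+\frac13\int\zeta^4f(u)|D^2u|^2\dn\lesssim\frac E{\ell^2}+\frac{(DS)^{1/2}}\ell+\delta^{-\omega}\int_{\{\kappa\leq u\leq2\kappa\}}u^{\omega-2}u'^4\dn.
\]
By Definition~\ref{DefSol}b) with $\alpha=-1+\eps/2$, the time integral of the last term tends to zero as $\kappa\to0$. We integrate in time, absorb $\sup S$, and let first $\kappa\to0$ and then $\delta\to0$. In this limit $f\uparrow1$ on $(0,\infty)$ and $F(s)\uparrow s^{2-n}/((n-1)(n-2))$, which proves the claim.
\end{proof}

\begin{lemma}[Almost solutions of the linear equation]\label{Linear}
Let $w\in L^1(Q)$ satisfy
\[
\Big|\iint_Qw\,(-\partial_t\varphi+\Delta^2\varphi)\dd x\dd t\Big|\leq e\sup_t\|\varphi(\cdot,t)\|_{C^3}\qquad\text{for all }\varphi\in C^\infty_{cpt}(Q).
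\]
Then there is a constant $c$ with $|c|\lesssim\|w\|_{L^1(Q)}$ such that for all $\lambda\in(0,\frac14]$
\[
\|w-c\|_{L^1(B_\lambda\times(-2\lambda^4,0))}\lesssim\lambda^7\|w\|_{L^1(Q)}+e.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the fundamental solution of $\partial_t+\Delta^2$, extended by zero to negative times. It is smooth away from the origin of space-time, and $\|D^k\Gamma(\cdot,t)\|_{L^1}\lesssim t^{-k/4}$ for $k\leq3$. Let $Q':=B_{1/4}\times(-\frac14,0)$. For $g\in C^\infty_{cpt}(Q')$ with $|g|\leq1$, the function
\[
\varphi(x,t):=\iint\Gamma(y-x,s-t)g(y,s)\dd y\dd s
\]
solves $-\partial_t\varphi+\Delta^2\varphi=g$, vanishes near $t=0$, and satisfies $\|\varphi(\cdot,t)\|_{C^3}\lesssim1$.

Let $\xi$ be smooth, supported in $B_1\times(-1,0]$, and equal to one on $B_{1/2}\times[-\frac12,0]$. Using $\xi\varphi$ as a test function, we get $|\iint g\,(w-\hat w)|\lesssim e$, where
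\[
\hat w(y,s):=-\iint_Qw(x,t)\,[-\partial_t+\Delta^2,\xi]\,\Gamma(y-x,s-t)\dd x\dd t.
\]
The coefficients of the commutator are supported at a positive distance from $Q'$, so $\|\hat w\|_{C^1(\overline{Q'})}\lesssim\|w\|_{L^1(Q)}$. Taking the supremum over $g$, we obtain $\|w-\hat w\|_{L^1(Q')}\lesssim e$. The claim follows with $c:=\hat w(0,0)$.
\end{proof}

\end{document}
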